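\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newenvironment{reminder}[1]{\medskip\noindent\textbf{Reminder of #1. }\itshape}{\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\OV}{\textsf{OV}}
\newcommand{\MaxIP}{\textsf{Max-IP}}
\newcommand{\IntOV}{\ensuremath{\Z}\textsf{-OV}}
\newcommand{\IntMaxIP}{\ensuremath{\Z}\textsf{-Max-IP}}
\newcommand{\FP}{\textsf{FP}}
\newcommand{\BCP}{\textsf{BCP}}
\newcommand{\WT}{\widetilde}

\title{Exact Maximum Inner Product in Low Dimensions\\ is Equivalent to Orthogonal Vectors}
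\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two lists of $n$ vectors in $\Z^d$, the problem \IntMaxIP\ asks for the largest inner product between them. Under the Orthogonal Vectors Conjecture (OVC), [Chen, CCC 2018] showed that it needs $n^{2-o(1)}$ time in $2^{O(\log^* n)}$ dimensions, and [Saha, Xu and Ye, 2026] extended this to every efficiently constructible superconstant dimension. We go further in three ways.
\begin{itemize}
\item \textbf{An Exact Converse.} OVC is also \emph{necessary} for this hardness. For $O(\log n)$-bit entries, as the constant dimension grows, the optimal time exponents of \IntMaxIP, Hopcroft's problem, $\ell_2$-Furthest Pair and Bichromatic $\ell_2$-Closest Pair all converge to the exponent of Orthogonal Vectors in $O(\log n)$ dimensions.
\item \textbf{Hardness in Smaller Dimensions.} Orthogonal Vectors in $c\log n$ dimensions reduces to $O(n^\eps)$ instances of Hopcroft's problem in $\WT O(c/\eps)$ dimensions. The previous bound was $\WT O((c/\eps)^2)$.
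\item \textbf{Breaking $n^{2-\Theta(1/d)}$.} Unconditionally, Hopcroft's problem on integer vectors of constant dimension $d$ has a randomized $n^{2-1/\WT O(\sqrt d)}$-time algorithm. So do the other three problems when the entries are at most $n^{1/\sqrt d}$ in absolute value.
\end{itemize}
All three results come from one lemma on totally real number fields, which lets us convert between one inner product of long integers and many inner products of short ones. We do not decide OVC itself.
\end{abstract}

\section{Introduction}

This paper concerns the following problems on integer vectors of small dimension.

\begin{defi}
Let $A$ and $B$ be lists of $n$ vectors in $\Z^d$. The problem $\IntMaxIP_{n,d}$ asks for $\max_{x\in A,y\in B}x\cdot y$. The problem $\IntOV_{n,d}$, or \emph{Hopcroft's problem}, asks whether $x\cdot y=0$ for some $x\in A$ and $y\in B$. Their restrictions to $\{0,1\}^d$ are $\MaxIP_{n,d}$ and $\OV_{n,d}$.
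\end{defi}

We also consider $\ell_2$-Furthest Pair (\FP) and Bichromatic $\ell_2$-Closest Pair (\BCP), always on integer points. We call \IntMaxIP, \IntOV, \FP\ and \BCP\ the \emph{four integer problems}. In constant dimension $d$, the fastest known algorithms for each of them take $n^{2-\Theta(1/d)}$ time \cite{Yao82,AESW91,Mat92,CZ24}.

\paragraph*{Hardness in Low Dimensions.}
The known lower bounds start from the following conjecture.

\begin{conj}[OVC \cite{Wil05}]
There is no $\delta>0$ such that $\OV_{n,c\log n}$ has an $O(n^{2-\delta})$-time algorithm for every constant $c$.
\end{conj}

Assuming OVC, Williams \cite{Wil18} ruled out truly subquadratic algorithms for the four problems in $\poly(\log\log n)$ dimensions. Chen \cite{Che18} lowered the dimension to $2^{O(\log^*n)}$ and conjectured that $\omega(1)$ suffices. This was recently confirmed, using number fields.

\begin{theo}[Saha, Xu and Ye \cite{SXY26}]\label{theo:SXY}
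Under OVC, the four integer problems require $n^{2-o(1)}$ time in every efficiently constructible dimension $d=\omega(1)$.
\end{theo}

\paragraph*{What Remains.}
These lower bounds were usually stated under the Strong Exponential Time Hypothesis (SETH), which implies OVC. Recent preprints refute even the Exponential Time Hypothesis \cite{Ope26,Ant26,Gas26}. To our knowledge OVC is still open, but it has lost its main support. It therefore matters whether the lower bounds depend on it.

\begin{ques}\label{q:one}
Can the hardness of the four problems rest on an assumption weaker than OVC? Or would a refutation of OVC give truly subquadratic algorithms, with one exponent for all constant dimensions?
\end{ques}

Theorem~\ref{theo:SXY} says that the saving in the exponent tends to $0$ as $d$ grows, but it does not determine the rate.

\begin{ques}\label{q:two}
Is $\Theta(1/d)$ the right saving?
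\end{ques}

\subsection{Our Results}

An integer has \emph{$L$ bits} if its absolute value is less than $2^L$. Let $e(\OV)$ be the infimum of all $e$ such that $\OV_{n,c\log n}$ can be solved in $O(n^e)$ time for every constant $c$. Thus OVC says that $e(\OV)=2$. For one of the four integer problems $\Pi$, let $e(\Pi)$ be the infimum of all $e$ such that, for all constants $d$ and $k$, the problem in dimension $d$ with $(k\log n)$-bit entries can be solved in $O(n^e)$ time.

\subsubsection*{Equivalence with Orthogonal Vectors}

Our main theorem answers Question~\ref{q:one}.

\begin{theo}[Main Theorem]\label{theo:main}
Both for deterministic and for bounded-error randomized algorithms,
\[
e(\IntMaxIP)=e(\IntOV)=e(\FP)=e(\BCP)=e(\OV).
\]
In particular, each of the four problems has an $O(n^{2-\delta})$-time algorithm for $O(\log n)$-bit entries in every constant dimension, with a single $\delta>0$, if and only if OVC is false.
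\end{theo}

That the four exponents are at least $e(\OV)$ is the direction proved in \cite{SXY26}. The new direction is the following reduction.

\begin{theo}\label{theo:converse}
For all constants $d,k\ge1$ and $\eps>0$ there is a constant $c$ such that $\IntMaxIP_{n,d}$ with $(k\log n)$-bit entries reduces deterministically, in $O(n^{1+\eps})$ time, to $O(n^\eps)$ instances of $\OV_{n,c\log n}$.
\end{theo}

The closest earlier result we know, by Chen and Williams \cite[Appendix B]{CW19}, reduces constant-dimensional \IntOV\ to \OV\ in polylogarithmic dimension. A failure of OVC would say nothing about that dimension. Theorem~\ref{theo:converse} extends to every fixed semialgebraic condition on a pair of points (Corollary~\ref{cor:semi}). Its proof also reduces \IntMaxIP\ to \IntOV, which addresses a question in \cite[Section 7]{Che18}.

\subsubsection*{Hardness in Smaller Dimensions}

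We also strengthen the known direction.

\begin{theo}\label{theo:forward}
For all constants $c\ge1$ and $0<\eps\le1/2$ there is an $\ell=O\big(\frac c\eps\log\frac c\eps\big)$ such that $\OV_{n,c\log n}$ and $\MaxIP_{n,c\log n}$ reduce deterministically, in $n^{1+\eps+o(1)}$ time, to $O(n^\eps)$ instances of $\IntOV_{n,\ell+1}$ with entries of absolute value $O(n^\eps)$.
\end{theo}

Like its predecessors, the reduction cuts a Boolean vector into $\ell$ blocks of $b$ bits and encodes each block by $O(1)$ integers. The size of these integers controls the number of instances. The table compares the constructions, with $c$ and $\eps$ as in Theorem~\ref{theo:forward}.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l|c|c|c}
 & size of the integers & dimension for \IntOV & for \IntMaxIP, \FP, \BCP\\\hline
\cite{Che18} & $\ell^{\,6^{\log^*b}\,b}$ & $2^{O(\log^*n)}$ & $2^{O(\log^*n)}$\\
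\cite[Lemma 3.1]{SXY26} & $\ell^{O(b\sqrt\ell)}$ & $\WT O((c/\eps)^2)$ & $\WT O((c/\eps)^4)$\\
this paper & $\ell^{O(b)}$ & $\WT O(c/\eps)$ & $\WT O((c/\eps)^2)$
\end{tabular}
\end{center}
The bound $\ell^{O(b)}$ is the one that Chen named as the ideal target. It gives an $O(1)$-reduction family in the sense of \cite[Appendix B]{Che18}.

\subsubsection*{Faster Algorithms}

For Hopcroft's problem over the integers, the answer to Question~\ref{q:two} is no.

\begin{theo}\label{theo:algo}
Fix $d\ge2$. There are randomized algorithms, correct with high probability, for the following tasks.
\begin{enumerate}
\item Solving $\IntOV_{n,d}$ with $n^{o(1)}$-bit entries, and counting the orthogonal pairs, in time
\[
O\Big(n^{2-1/O(\sqrt d\,\log^{5/2}d)}\Big).
\]
\item Solving \IntMaxIP, \FP\ and \BCP\ in dimension $d$ with $(k\log n)$-bit entries, for any fixed real $0<k\le1$, in time
\[
O\Big(n^{2-1/O((\sqrt d+kd)\log^5d)}\Big).
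\]
\end{enumerate}
\end{theo}

For all sufficiently large $d$, the first bound improves on the $O(n^{2-2/(d+1)})$ bound of \cite{CZ24}. The second improves on $n^{2-\Theta(1/d)}$ when $k=o(1/\log^5d)$, but not for $k=1$. The geometric algorithms accept real inputs, whereas ours need integers.

\subsection{Intuition for the Reductions}

\paragraph*{One Lattice, Two Boxes.}
The integers of a totally real number field of degree $D$ form a lattice in $\R^D$ that is closed under coordinatewise multiplication. The coordinates of a nonzero lattice point have product at least $1$ in absolute value. Hence a lattice point of bounded size is determined by one coordinate known very precisely, or by the other coordinates known roughly. If the root discriminant is bounded, then every axis-parallel box of volume $C^D$, whatever its shape, contains a lattice point.

Using a cube, we can store one bit in each coordinate and then record only the first coordinate. This \emph{packs} many bits into one long integer. Using a box that is very thin in the first direction, we can store a long integer in the first coordinate and then record only the others. This \emph{splits} a long integer into many short ones. Both operations respect sums of products.

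\paragraph*{Making the Guesses Cheap.}
After splitting, an inner product of $N$-bit integers is determined by $O(N)$ inner products of constant size. Once their values are guessed, checking them is an \OV\ instance. But there are $2^{O(N)}$ guesses, and we can afford only $2^{\eps N}$. So we first shorten the integers. We cut $x$ into digits of $N/T^2$ bits and $y$ into digits of $N/T$ bits. Long multiplication then has $O(T)$ carries, and each is only about as long as a digit of $x$. We guess the carries and add the squares of the resulting equations. What remains is one equation on $O(N/T)$-bit integers.

\paragraph*{Where $\sqrt d$ Comes From.}
After hashing, splitting and a random shift, orthogonality depends on a collection of sums of $d$ independent random bits. Such a sum typically deviates from its mean by about $\sqrt d$. A polynomial only has to be correct on this range, so degree about $\sqrt d$ per sum is enough.

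\subsection{Related Works}

\paragraph*{Multiplication Codes.}
Saha, Xu and Ye \cite{SXY26} were the first to apply number fields to these problems, drawing on OpenAI's disproof of the unit distance conjecture. They encode bits in valuations at split primes, and use the norm to separate values in one embedding. We keep the norm argument but work only with real embeddings. Codes from class field towers go back to Lenstra \cite{Len86} and Guruswami \cite{Gur03}. Splitting is an integer analogue of the multiplication method of Chudnovsky and Chudnovsky \cite{CC88}. Rubinstein \cite{Rub18} brought algebraic geometry codes into fine-grained complexity, and Chen and Williams \cite{CW19} used them to prove several Boolean problems equivalent to \OV.

\paragraph*{Other Borrowed Ideas.}
Making a construction uniform by Chinese remaindering and exhaustive search is from \cite{Che18}. Guessing carries and summing squares is from Abboud, Lewi and Williams \cite{ALW14}; we add the two digit lengths. Our algorithm follows the polynomial method of \cite{AWY15,AW15}. It combines random shifts with interpolation near the mean, as Alman and Williams \cite{AW17} did for the Hadamard matrix.

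\subsection*{Organization of the Paper}
Section~\ref{sec:prelim} collects the results we cite. Section~\ref{sec:maps} constructs the packing and splitting maps. Section~\ref{sec:hard} proves Theorem~\ref{theo:forward}, Section~\ref{sec:converse} proves Theorems~\ref{theo:converse} and~\ref{theo:main}, and Section~\ref{sec:algo} proves Theorem~\ref{theo:algo}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, $x\circ y$ is the coordinatewise product, and $I_N$ is the set of $N$-bit integers. We use the word RAM with $O(\log n)$-bit words. The input size is always large in terms of the fixed parameters. An $O(\cdot)$ in an exponent hides an absolute constant, while one in front of a running time or a count may depend on the fixed parameters. We use the prime number theorem and the Chinese remainder theorem freely.

\subsection{Rectangular Matrix Multiplication}

\begin{theo}[Coppersmith \cite{Cop82}]\label{theo:MM}
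Over a prime field of size $\poly(N)$, an $N\times N^{0.17}$ matrix and an $N^{0.17}\times N$ matrix can be multiplied in $N^{2+o(1)}$ time.
\end{theo}

\subsection{Number Fields}

\begin{theo}[Golod and Shafarevich \cite{GS64}; see \cite{Roq67}]\label{theo:GS}
There is a constant $\Delta\ge1$ such that, for every power of two $D\ge2$, some totally real number field of degree $D$ has discriminant at most $\Delta^D$.
\end{theo}

This is the standard consequence of the existence of a real quadratic field with an infinite Hilbert $2$-class field tower. The subfields of the tower that contain the base are totally real and have the same root discriminant. Every degree $2^j$ occurs, because a finite $2$-group has subgroups of every possible index.

Let $K$ be such a field, with embeddings $\sigma_1,\dots,\sigma_D$ and ring of integers $\mathcal O_K$. We need the following textbook facts \cite[Chapters I and III]{Neu99}. The set $\Lambda=\{(\sigma_1(a),\dots,\sigma_D(a)):a\in\mathcal O_K\}$ is a full-rank lattice, and nonzero elements of $\mathcal O_K$ have nonzero integer norm. The dual lattice $\Lambda^*$ is the image of the inverse different, whose norm is the reciprocal of the discriminant. Hence
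\begin{equation}\label{eq:dual}
\prod_{j=1}^D|\xi_j|\ge\Delta^{-D}\qquad\text{for every nonzero }\xi\in\Lambda^*.
\end{equation}

\section{Packing and Splitting Inner Products}\label{sec:maps}

\subsection{A Lattice Meeting All Large Boxes}

Part (c) below is a form of the Riemann--Roch principle for number fields (compare \cite{GS00}). We prove the version we need.

\begin{lemma}\label{lm:lattice}
There is an absolute integer constant $\rho\ge2$ such that, for every power of two $D\ge2$, some lattice $\Lambda\subset\R^D$ has the following properties.
\begin{enumerate}
\item[(a)] If $\alpha,\beta\in\Lambda$, then $\alpha\circ\beta\in\Lambda$.
\item[(b)] If $z\in\Lambda$ and $\prod_j|z_j|<1$, then $z=0$.
\item[(c)] Every box $\prod_j[c_j-r_j,c_j+r_j]$ with $r_j>0$ and $\prod_jr_j\ge\rho^D$ contains a point of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Lambda$ as in Section~\ref{sec:prelim} and $\rho=\lceil2\Delta\rceil$. Parts (a) and (b) are immediate.

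For (c), multiply the $j$-th coordinate by $2/r_j$. The lattice becomes a lattice $\Gamma$, and the box becomes $c'+[-2,2]^D$ for some $c'$. By \eqref{eq:dual}, every nonzero $\xi\in\Gamma^*$ satisfies
\begin{equation}\label{eq:dual2}
\prod_j|\xi_j|\ge\Delta^{-D}\prod_j(r_j/2)\ge1.
\end{equation}
Let $S(\xi)=\prod_j\big(\frac{\sin\pi\xi_j}{\pi\xi_j}\big)^2$, with $S(0)=1$. By \eqref{eq:dual2}, $S(\xi)\le\pi^{-2D}$ for nonzero $\xi\in\Gamma^*$. Applying \eqref{eq:dual2} to differences shows that each cube $v+[0,1)^D$, $v\in\Z^D$, contains at most one point of $\Gamma^*$. Summing the supremum of $S$ over these cubes gives
\[
\sum_{\xi\in\Gamma^*}S(\xi)\le\Big(2+2\sum_{i\ge1}\frac1{\pi^2i^2}\Big)^D=(7/3)^D.
\]
Let $g$ be the fourfold convolution of the indicator function of $[-\frac12,\frac12]^D$. It is continuous, it is supported in $[-2,2]^D$, and its Fourier transform $S^2$ is summable over $\Gamma^*$. Poisson summation gives
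\[
\det(\Gamma)\sum_{\gamma\in\Gamma}g(\gamma-c')\ \ge\ 1-\sum_{\xi\in\Gamma^*\setminus\{0\}}S(\xi)^2\ \ge\ 1-\Big(\frac7{3\pi^2}\Big)^D>0.
\]
So some $\gamma\in\Gamma$ lies in $c'+[-2,2]^D$.
\end{proof}

\subsection{Packing}

\begin{defi}
A map $\psi:\{0,1\}^b\to\Z_{\ge0}$ is \emph{$\ell$-packing} if, for all $x_1,\dots,x_\ell,y_1,\dots,y_\ell\in\{0,1\}^b$, the integer $\sum_i\psi(x_i)\psi(y_i)$ determines the vector $\sum_ix_i\circ y_i$. A \emph{decoder} computes this vector from the integer. It may behave arbitrarily on integers that never occur.
\end{defi}

\begin{theo}\label{theo:pack}
There is an absolute constant $\kappa$ such that, for all $\ell\ge2$ and $b\ge1$, there is an $\ell$-packing map with values less than $\ell^{\kappa b}$. For fixed $\ell$, after $2^{o(b)}$ preprocessing time, the map and its decoder run in $\poly(b)$ time.
\end{theo}

The bound is optimal up to $\kappa$. There are $(\ell+1)^b$ vectors to distinguish, so every $\ell$-packing map takes a value of at least $\ell^{(b-1)/2}$.

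\begin{proof}
\textbf{Existence.} Let $D\le2b$ be the least power of two that is at least $\max(b,2)$, and pad all bit vectors with zeros to length $D$. Put
\[
M=16\ell\rho,\qquad H=(\ell+1)M^2,\qquad Q=H^D.
\]
By Lemma~\ref{lm:lattice}(c), for each bit vector $x$ there is an $\alpha(x)\in\Lambda$ with $Mx_j\le\alpha(x)_j\le Mx_j+2\rho$ for all $j$. Define $\psi(x)=\lfloor Q\alpha(x)_1\rfloor$.

Given $x_1,\dots,x_\ell,y_1,\dots,y_\ell$, let $u=\sum_ix_i\circ y_i$ and $z=\sum_i\alpha(x_i)\circ\alpha(y_i)$. Then $z\in\Lambda$, and
\[
0\le z_j-M^2u_j\le\ell(4\rho M+4\rho^2)<M^2 .
\]
So $z$ determines $u$, and $0\le z_j<H$. Since $0\le\alpha(x)_1\le2M$, we also have
\[
0\le Q^2z_1-\sum_i\psi(x_i)\psi(y_i)\le4\ell QM.
\]
Suppose two inputs give the same sum, and let $z,z'$ be their lattice points. Then
\[
\prod_j|z_j-z'_j|\le\frac{4\ell M}Q\,H^{D-1}=\frac{4\ell M}H<1,
\]
so $z=z'$ by Lemma~\ref{lm:lattice}(b). Thus $\psi$ is $\ell$-packing. Its values are at most $2MH^D<\ell^{\kappa_0b}$ for an absolute integer constant $\kappa_0\ge1$.

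\medskip\noindent\textbf{Construction.} Fix $\ell$. We may assume that $b$ is large, since finitely many maps can be stored in the algorithm. Let $b_0=\lceil\frac12\log b\rceil$. There are $2^{O(\sqrt b\log b\log\ell)}$ maps from $\{0,1\}^{b_0}$ to $\{0,\dots,\ell^{\kappa_0b_0}-1\}$. Each can be tested on all $2^{2\ell b_0}=\poly(b)$ inputs. So exhaustive search finds an $\ell$-packing map $\psi_0$ among them, with its decoding table, in $2^{o(b)}$ time.

Let $P=\ell^{2\kappa_0b_0+1}$, so that $b\le P\le\poly(b)$. Let $t=\lceil b/b_0\rceil$, and choose distinct primes $q_1,\dots,q_t\in(P,P^2]$. Cut $x$, padded with zeros, into pieces $x^{(1)},\dots,x^{(t)}$ of length $b_0$. Let $\psi(x)$ be the least nonnegative integer congruent to $\psi_0(x^{(r)})$ modulo $q_r$ for every $r$. Reducing $\sum_i\psi(x_i)\psi(y_i)$ modulo $q_r$ gives exactly $\sum_i\psi_0(x_i^{(r)})\psi_0(y_i^{(r)})$, because this sum is less than $P$. The table then decodes the $r$-th piece. Finally, $\psi(x)<P^{2t}\le\ell^{12\kappa_0b}$.
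\end{proof}

\subsection{Splitting}

\begin{defi}
A map $\phi:I_N\to\Z^D$ is \emph{$\ell$-splitting} if, for all $x_1,\dots,x_\ell,y_1,\dots,y_\ell\in I_N$, the vector $\sum_i\phi(x_i)\circ\phi(y_i)$ determines the integer $\sum_ix_iy_i$. We call $D$ its \emph{length}, and define decoders as before.
\end{defi}

\begin{theo}\label{theo:split}
There is an absolute constant $\kappa$ such that, for all $\ell\ge2$ and $N\ge\log\ell$, there is an $\ell$-splitting map on $I_N$ of length at most $\kappa N/\log\ell$, with entries of absolute value at most $\ell^\kappa$. For fixed $\ell$, after $2^{o(N)}$ preprocessing time, the map and its decoder run in $\poly(N)$ time.
\end{theo}

\begin{proof}
\textbf{Existence.} Let $D$ be the least power of two with $D-1\ge N/\log\ell$. Then $2\le D\le4N/\log\ell$ and $2^N\le\ell^{D-1}$. Put
\[
\eta=\frac1{8\ell\,2^N},\qquad r=8\rho^2\ell^2,\qquad Q=4\ell^6r.
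\]
We have $\eta r^{D-1}\ge\rho^D$. So for each $x\in I_N$, Lemma~\ref{lm:lattice}(c) gives an $\alpha(x)\in\Lambda$ with
\[
|\alpha(x)_1-x|\le\eta\qquad\text{and}\qquad|\alpha(x)_j|\le r\quad(2\le j\le D).
\]
Let $\phi(x)$ consist of the numbers $Q\alpha(x)_j$ for $2\le j\le D$, rounded toward zero. They have absolute value at most $Qr\le\ell^{\kappa_1}$ for an absolute integer constant $\kappa_1$.

Given an input, let $z=\sum_i\alpha(x_i)\circ\alpha(y_i)\in\Lambda$. Then
\[
\Big|z_1-\sum_ix_iy_i\Big|\le\ell(2^{N+1}\eta+\eta^2)<\frac12 .
\]
So $z$ determines $\sum_ix_iy_i$, and $|z_1|\le\ell4^N$. For $j\ge2$, the number $\sum_i\phi(x_i)_j\phi(y_i)_j$ is within $2\ell Qr$ of $Q^2z_j$.

Suppose two inputs give the same vector, and let $z,z'$ be their lattice points. Then $|z_j-z'_j|\le4\ell r/Q=\ell^{-5}$ for $j\ge2$, while $|z_1-z'_1|\le2\ell4^N\le\ell^{4(D-1)}$. The product of these $D$ bounds is less than $1$. Hence $z=z'$, and $\phi$ is $\ell$-splitting.

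\medskip\noindent\textbf{Construction.} Fix $\ell$ and let $N$ be large. Put $N_1=\lceil2\log N\rceil$, and choose $t=\lceil4N/(N_1-1)\rceil$ distinct primes $q_1,\dots,q_t\in[2^{N_1-1},2^{N_1})$. Then $tN_1\le5N$, and $\prod_jq_j\ge2^{4N}>2\ell4^N$. Given an $\ell$-splitting map $\phi_1$ on $I_{N_1}$, define
\[
\phi(x)=\big(\phi_1(x\bmod q_1),\dots,\phi_1(x\bmod q_t)\big).
\]
The decoder of $\phi_1$ recovers $\sum_ix_iy_i$ modulo each $q_j$, and these residues determine it. So $\phi$ is $\ell$-splitting. The entry bound is unchanged, and the ratio of the length to the number of input bits grows by a factor of at most $5$.

Apply this step twice. It remains to find a map on $I_{N_2}$, where $N_2=\lceil2\log N_1\rceil$, of length at most $4N_2/\log\ell$ and with entries bounded by $\ell^{\kappa_1}$. One exists by the first part. Since $|I_{N_2}|=O(\log^2N)$, exhaustive search finds it and its decoding table in $2^{\poly(\log N)}$ time. The final length is at most $100N/\log\ell$.
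\end{proof}

From now on, $\kappa$ is a positive integer for which both theorems hold.

\section{Hardness of the Four Integer Problems}\label{sec:hard}

\subsection{From \OV\ to Hopcroft's Problem}

\begin{reminder}{Theorem~\ref{theo:forward}}
For $\ell=O(\frac c\eps\log\frac c\eps)$, both $\OV_{n,c\log n}$ and $\MaxIP_{n,c\log n}$ reduce in $n^{1+\eps+o(1)}$ time to $O(n^\eps)$ instances of $\IntOV_{n,\ell+1}$ with entries $O(n^\eps)$.
\end{reminder}

\begin{proof}
Choose $\ell\ge2$ of the stated order with $2\kappa c(\log\ell)/\ell\le\eps$, and let $b=\lceil(c\log n)/\ell\rceil$. Pad each input vector $x$ with zeros and cut it into $\ell$ blocks of $b$ bits. Apply the packing map to every block to get $\Psi(x)\in\Z^\ell$. Then
\[
0\le\Psi(x)\cdot\Psi(y)<U:=\ell^{2\kappa b+1}=O(n^\eps),
\]
and the decoder recovers $x\cdot y$ from $\Psi(x)\cdot\Psi(y)$.

For each integer $0\le t<U$, form the \IntOV\ instance with vectors $(\Psi(x),1)$ for $x\in A$ and $(\Psi(y),-t)$ for $y\in B$. The answers tell us which values $\Psi(x)\cdot\Psi(y)$ occur. Decoding these values gives the set $\{x\cdot y:x\in A,\ y\in B\}$, which solves both problems.
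\end{proof}

\subsection{The Other Three Problems}

The next reductions are essentially those of \cite{Wil18,Che18}. We include a version that keeps all coordinates integral.

\begin{lemma}\label{lm:standard}
For fixed $d$ and $L$-bit entries, each of the following reductions takes $n\cdot\poly(L)$ time and produces one instance with $O(L)$-bit entries.
\begin{enumerate}
\item $\IntOV_{n,d}$ reduces to $\IntMaxIP_{n,d^2}$.
\item $\IntMaxIP_{n,d}$ reduces to \FP, and to \BCP, on $2n$ points in $\Z^{d+2}$.
\item \FP\ and \BCP\ in $\Z^d$ reduce to $\IntMaxIP_{n,d+2}$, with entries of $2L+O(1)$ bits.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from $(x\otimes x)\cdot(-y\otimes y)=-(x\cdot y)^2$. Part 3 follows from $\|x-y\|^2=(\|x\|^2,1,x)\cdot(1,\|y\|^2,-2y)$, with one side negated for \BCP.

For part 2, let $R=d2^L$, which bounds all norms. Put $M=21R$ and $W=100M^2R^2$. For an input vector $x$ let $r_x=\lfloor\sqrt{W-M^2\|x\|^2}\rfloor$, so that $9MR\le r_x\le10MR$. Map $x\in A$ to $\WT x=(Mx,r_x,0)$ and $y\in B$ to $\WT y=(\mp My,0,r_y)$, with the upper sign for \FP. Each squared norm is at most $W$ and at least $W-20MR>W-M^2$. Therefore
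\[
\|\WT x-\WT y\|^2=2W\pm2M^2(x\cdot y)-\theta_{xy},\qquad0\le\theta_{xy}<2M^2.
\]
So the largest such distance (for \FP) or the smallest (for \BCP) determines $\max x\cdot y$. For \FP, squared distances within one list are at most $5M^2R^2$, while those between the lists are at least $162M^2R^2$. The furthest pair thus has one point from each list.
\end{proof}

\section{Reducing the Integer Problems to \OV}\label{sec:converse}

We first express the sign of an inner product through equations. We then shorten the integers in these equations, and finally split them.

\subsection{Reading Off the Leading Digits}

Let $x,y\in I_N^d$, let $w\ge1$ be an integer, and put $m=d\lceil N/w\rceil$ and $E=m2^w$. Write $x_i=\sum_{0\le l<\lceil N/w\rceil}2^{wl}x_{i,l}$ with $|x_{i,l}|<2^w$. Define vectors in $\Z^m$ by
\[
X=(x_{i,l})_{i,l}\qquad\text{and}\qquad Y=(2^{wl}y_i)_{i,l}.
\]
Then $X\cdot Y=x\cdot y$, and $Y$ has $2N$-bit entries. For $s\ge0$, let $Y^{[s]}$ be $Y/2^s$ with every entry rounded toward zero, and put $u_s=X\cdot Y^{[s]}$. Note that $u_s=0$ for $s\ge2N$. Finally, define the integer intervals $J_0=(0,5E]$ and $J_s=(E,5E]$ for $s\ge1$.

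\begin{lemma}\label{lm:leading}
We have $x\cdot y>0$ if and only if $u_s\in J_s$ for some $0\le s\le2N$. In that case $s$ can be chosen so that also $|u_{s'}|\le5E$ for all $s'\ge s$.
\end{lemma}

\begin{proof}
We have $u_0=x\cdot y$, and $|u_s-2^{-s}x\cdot y|\le E$ for every $s$. So $u_s\in J_s$ implies $x\cdot y>0$.

Conversely, suppose $x\cdot y>0$, and take the least $s\ge0$ with $2^{-s}x\cdot y\le4E$. Then $s\le2N$ because $x\cdot y<d4^N$, and $|u_{s'}|\le5E$ for all $s'\ge s$. If $s=0$, then $u_s>0$. Otherwise $2^{-s}x\cdot y>2E$ by minim\-al\-ity, so $u_s>E$.
\end{proof}

\begin{rem}
The test $u_s=v$ says that $(X,1)$ and $(Y^{[s]},-v)$ are orthogonal. Take $w=\lceil\eps\log n\rceil$ and use binary search on the maximum. For $k\ge1$ and $\eps\le1$, this already reduces $\IntMaxIP_{n,d}$ with $(k\log n)$-bit entries to $O(n^\eps\log^2n)$ instances of \IntOV\ in dimension $O(dk/\eps)$.
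\end{rem}

\subsection{Shortening the Integers}

\begin{lemma}\label{lm:short}
Fix $d\ge1$ and an integer $T\ge2$, and put $\ell=(dT^2+1)^2$. Let $N$ be a sufficiently large multiple of $T^2$, and put $W=N/T$. There are maps $f$ and $g_\tau$ from $I_N^d$ to $I_{5W}^\ell$, where $\tau$ ranges over an explicit set of size at most $2^{3W}$, such that
\[
x\cdot y>0\iff f(x)\cdot g_\tau(y)=0\text{ for some }\tau .
\]
The maps can be evaluated in $\poly(N)$ time.
\end{lemma}

\begin{proof}
Use the notation above with $w=N/T^2$, so that $m=dT^2$. An index is a tuple of integers $\tau=(s,v_0,\dots,v_{2T-1})$ with $0\le s\le2N$, with $v_0\in J_s$, and with $|v_r|\le5E$ for all $r$. The number of indices is at most
\[
(2N+1)(10E+1)^{2T}=(2N+1)(10m2^w+1)^{2T}\le2^{3W},
\]
since $Tw=W$ and $N$ is large. Call $\tau$ \emph{valid} for $(x,y)$ if $v_r=u_{s+rW}$ for all $r$. By Lemma~\ref{lm:leading}, $x\cdot y>0$ if and only if a valid index exists.

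Set $v_{2T}=0$, which equals $u_{s+2TW}$. Put $a=(X,1)$, and for $0\le r<2T$ put
\[
b_r=\big(Y^{[s+rW]}-2^WY^{[s+(r+1)W]},\ \ 2^Wv_{r+1}-v_r\big)\in\Z^{m+1}.
\]
Then
\[
a\cdot b_r=(u_{s+rW}-v_r)-2^W(u_{s+(r+1)W}-v_{r+1}).
\]
By downward induction on $r$, the index $\tau$ is valid if and only if $a\cdot b_r=0$ for all $r$. Define
\[
f(x)=a\otimes a\qquad\text{and}\qquad g_\tau(y)=\sum_rb_r\otimes b_r.
\]
Then $f(x)\cdot g_\tau(y)=\sum_r(a\cdot b_r)^2$, which vanishes exactly when $\tau$ is valid.

Up to sign, the first $m$ entries of $b_r$ are blocks of $W$ binary digits of entries of $Y$. Its last entry has absolute value at most $10m2^{w+W}<2^{2W}$, since $w\le W/2$. So the entries of $f(x)$ and $g_\tau(y)$ are at most $2T\cdot2^{4W}<2^{5W}$ in absolute value.
\end{proof}

\subsection{From Short Integers to Boolean Vectors}

\begin{theo}\label{theo:cover}
For all $d\ge1$ and $\eps>0$ there is a constant $c$ with the following property. For all large $N$, there is a family of at most $2^{\eps N}$ pairs of maps $F,G:I_N^d\to\{0,1\}^{cN}$ such that, for all $x,y\in I_N^d$,
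\[
x\cdot y>0\iff F(x)\cdot G(y)=0\text{ for some pair }(F,G)\text{ in the family}.
\]
The family can be listed in $O(2^{\eps N})$ time, and each map can then be evaluated in $\poly(N)$ time.
\end{theo}

\begin{proof}
Let $T$ be a large constant and round $N$ up to a multiple of $T^2$. Take $\ell,W,f,g_\tau$ from Lemma~\ref{lm:short}. Let $\phi$ be the $\ell$-splitting map on $I_{5W}$ from Theorem~\ref{theo:split}. Its length is $D\le5\kappa W/\log\ell$. Let $\Sigma=\{-\ell^\kappa,\dots,\ell^\kappa\}^\ell$, a set of constant size. For $1\le j\le D$ define
\[
a_j(x)=\big(\phi(f(x)_i)_j\big)_{i=1}^\ell\in\Sigma,\qquad
b_{j,\tau}(y)=\big(\phi(g_\tau(y)_i)_j\big)_{i=1}^\ell\in\Sigma .
\]
From the vector $\big(a_j(x)\cdot b_{j,\tau}(y)\big)_{j=1}^D$, the decoder computes $f(x)\cdot g_\tau(y)$. This vector has entries of absolute value at most $\ell^{2\kappa+1}$. The number of integer vectors in that range is at most
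\[
\ell^{(2\kappa+3)D}\le2^{5\kappa(2\kappa+3)W}.
\]
Let $V$ be the set of those on which the decoder outputs $0$.

The family has one pair $(F,G)$ for each $\tau$ and each $v\in V$. The coordinates are indexed by $(j,\sigma)\in\{1,\dots,D\}\times\Sigma$, and
\[
F(x)_{j,\sigma}=1\iff\sigma=a_j(x),\qquad\qquad G(y)_{j,\sigma}=1\iff\sigma\cdot b_{j,\tau}(y)\ne v_j .
\]
So $F(x)\cdot G(y)=0$ if and only if $a_j(x)\cdot b_{j,\tau}(y)=v_j$ for all $j$. This holds for some $v\in V$ if and only if $f(x)\cdot g_\tau(y)=0$. Lemma~\ref{lm:short} now gives the claimed equivalence.

The dimension is $D|\Sigma|\le cN$ for a constant $c$. The size of the family and the time to list it are $2^{O(N/T)}$, where the hidden constant does not depend on $T$. A large enough $T$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:converse}]
We find the maximum by binary search. For an integer threshold $t$, the condition $x\cdot y\ge t$ is the same as $(x,1)\cdot(y,1-t)>0$. These vectors have $N$-bit entries for $N=\lfloor3k\log n\rfloor$. Theorem~\ref{theo:cover}, with $\eps/(6k)$ in place of $\eps$, reduces each of the $O(\log n)$ tests to at most $n^{\eps/2}$ instances of \OV\ in dimension $O(\log n)$.
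\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
All the exponents are at least $1$, and $\eps$ is arbitrary in Theorems~\ref{theo:forward} and~\ref{theo:converse}. So Theorem~\ref{theo:forward}, Lemma~\ref{lm:standard}(1) and Theorem~\ref{theo:converse} give, in this order,
\[
e(\OV)\le e(\IntOV)\le e(\IntMaxIP)\le e(\OV).
\]
Parts 2 and 3 of Lemma~\ref{lm:standard} give $e(\FP)=e(\BCP)=e(\IntMaxIP)$. All these reductions are deterministic. For randomized algorithms, repeat each call $O(\log n)$ times and take the majority answer.
\end{proof}

\subsection{Semialgebraic Conditions}

\begin{cor}\label{cor:semi}
Let $\Phi(x,y)$ be a fixed Boolean combination of polynomial inequalities with integer coefficients, and fix $\eps>0$. Given two lists of $n$ points with $O(\log n)$-bit entries, deciding whether some pair satisfies $\Phi$ reduces in $O(n^{1+\eps})$ time to $O(n^\eps)$ instances of $\OV_{n,O(\log n)}$.
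\end{cor}

\begin{proof}
Over the integers, the negation of $P>0$ is $1-P>0$. So $\Phi$ is a disjunction of conjunctions of strict inequalities $P(x,y)>0$. Each $P(x,y)$ is the inner product of a vector of monomials in $x$ with a vector of polynomials in $y$. These vectors have constant dimension and $O(\log n)$-bit entries, so Theorem~\ref{theo:cover} applies, and we use it with a sufficiently small constant in place of $\eps$. For a conjunction, choose one pair of maps per inequality in all possible ways, and concatenate their outputs. For a disjunction, take the union of the families.
\end{proof}

\section{Faster Algorithms in Constant Dimension}\label{sec:algo}

Both parts of Theorem~\ref{theo:algo} come from one counting algorithm.

\begin{theo}\label{theo:count}
There is an absolute constant $C$ with the following property. Fix $\ell\ge2$ and $0<\gamma\le1/(C\sqrt\ell\log^{5/2}\ell)$. Let $A,B$ be lists of $n$ vectors in $\Z^\ell$, and let $J$ be an interval of at most $n^{2\gamma}$ integers, where all entries and endpoints have $n^{o(1)}$ bits. Then the pairs $(x,y)\in A\times B$ with $x\cdot y\in J$ can be counted in $n^{2-2\gamma+o(1)}$ time, with high probability.
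\end{theo}

\subsection{Interpolation on an $\ell_1$-Ball}

\begin{lemma}\label{lm:interp}
Let $1\le m\le R$ be integers and let $q>2R$ be a prime. Every function from $\{v\in\Z^m:\|v\|_1\le R\}$ to $\F_q$ agrees with a polynomial over $\F_q$ of total degree at most $2R$. The polynomial can be computed from the table of values in $2^{O(R)}\poly(\log q)$ time.
\end{lemma}

\begin{proof}
List the integers as $t_0,t_1,t_2,\ldots=0,1,-1,2,-2,\dots$. The first $2R+1$ of them are distinct modulo $q$. Let $K=\{k\in\Z_{\ge0}^m:\sum_jk_j\le2R\}$, so that $|K|\le2^{3R}$. The points $t_k=(t_{k_1},\dots,t_{k_m})$ with $k\in K$ include the whole ball. Extend the function by zero to the remaining points $t_k$.

For $k\in K$, let $P_k(v)=\prod_j\prod_{i<k_j}(v_j-t_i)$, which has degree at most $2R$. For $k'\in K$, we have $P_k(t_{k'})\ne0$ if and only if $k'\ge k$ coordinatewise. So the matrix $(P_k(t_{k'}))$ is triangular with nonzero diagonal, and solving the linear system gives the polynomial.
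\end{proof}

\subsection{The Counting Algorithm}

\begin{proof}[Proof of Theorem~\ref{theo:count}]
Let $\lambda=\lceil\gamma\log n\rceil$ and $s=2^\lambda$. Partition each list into $\lceil n/s\rceil$ groups of size at most $s$. We will count the desired pairs for every pair of groups. In Steps 1--4, every $O(\cdot)$ hides an absolute constant.

\paragraph*{Step 1: Hashing.}
Choose a uniformly random prime $p<s^6$. Call $(x,y)$ a \emph{hit} if $x\cdot y$ is congruent modulo $p$ to an element of $J$. If $x\cdot y\in J$, the pair is always a hit. Otherwise, each of the at most $s^2$ numbers $x\cdot y-t$ with $t\in J$ is nonzero and has $n^{o(1)}$ prime factors. There are $s^6/O(\lambda)$ primes to choose from, so the pair is a hit with probability at most $s^{-3}$.

\paragraph*{Step 2: Splitting.}
Let $\phi$ be the $\ell$-splitting map on $I_{6\lambda}$, padded with zeros to length $D=\lfloor6\kappa\lambda/\log\ell\rfloor$. For $1\le j\le D$ and any input vector $x$, put $a_j(x)=\big(\phi(x_i\bmod p)_j\big)_{i=1}^\ell$. The $D$ numbers $a_j(x)\cdot a_j(y)$ determine whether $(x,y)$ is a hit.

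Let $M=2^h$ be the least power of two greater than $2\ell^{2\kappa+1}$. Each $a_j(x)\cdot a_j(y)$ is determined by its residue modulo $M$. Note that $3\log\ell\le h=O(\log\ell)$ and $4\lambda\le Dh=O(\lambda)$.

\paragraph*{Step 3: Random Shifts.}
Choose $r_j,r'_j\in\{0,\dots,M-1\}^\ell$ uniformly and independently for all $j$. For $x\in A$ and $y\in B$ define, with all values reduced modulo $M$,
\[
\WT a_j=a_j(x)+r_j,\qquad\xi_j=\WT a_j\cdot r'_j,\qquad\quad
\WT b_j=a_j(y)+r'_j,\qquad\eta_j=r_j\cdot a_j(y).
\]
The first two depend only on $x$, and the last two only on $y$. They satisfy
\[
a_j(x)\cdot a_j(y)\equiv\WT a_j\cdot\WT b_j-\xi_j-\eta_j\pmod M.
\]
For $0\le e,f<h$, let $z_{j,e,f,i}$ be the product of bit $e$ of $\WT a_{j,i}$ and bit $f$ of $\WT b_{j,i}$. Put $u_{j,e,f}=\sum_{i=1}^\ell z_{j,e,f,i}$. This defines a vector $u$ of length $m=Dh^2$, and
\[
\WT a_j\cdot\WT b_j=\sum_{e,f}2^{e+f}u_{j,e,f}.
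\]
Hence there is a $\{0,1\}$-valued function $H(\xi,\eta,u)$, computable in $\poly(\lambda)$ time, that indicates whether $(x,y)$ is a hit. We let $H$ take arbitrary values in $\{0,1\}$ on arguments that come from no pair.

Fix $x$, $y$, $p$, $e$ and $f$. The $D\ell$ bits $z_{j,e,f,i}$ are independent, each with mean $1/4$. Apply Hoeffding's inequality to $\sum_j\pm(u_{j,e,f}-\ell/4)$ for each of the $2^D$ choices of signs. This gives
\[
\Pr\Big[\sum_j|u_{j,e,f}-\ell/4|\ge D\sqrt{\ell h}\Big]\le2^D\exp(-2Dh)\le2^{-Dh}\le s^{-4}.
\]
Take a union bound over the $h^2\le s$ choices of $(e,f)$. With probability at least $1-s^{-3}$,
\begin{equation}\label{eq:ball}
\big\|u-\lfloor\ell/4\rfloor\mathbf 1\big\|_1\le R:=\big\lceil m(\sqrt{\ell h}+1)\big\rceil=O\big(\lambda\sqrt\ell\log^{3/2}\ell\big).
\end{equation}

\paragraph*{Step 4: A Low-Rank Formula.}
Choose a prime $q\in(s^2,2s^2]$. For each of the $M^{2D}=2^{O(\lambda)}$ values of $(\xi,\eta)$, Lemma~\ref{lm:interp} gives a polynomial in $u$ over $\F_q$, of degree at most $2R$, that equals $H(\xi,\eta,u)$ on the ball \eqref{eq:ball}. Substitute $u_{j,e,f}=\sum_iz_{j,e,f,i}$ and reduce using $z^2=z$. The result has the form $\sum_Sc_{\xi,\eta,S}\,z_S$, where $z_S$ ranges over the multilinear monomials of degree at most $2R$ in $m\ell$ variables. Since $m\le R$, the number of these monomials is at most
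\[
\binom{m\ell+2R}{2R}=2^{O(R\log\ell)}.
\]
Each $z_S$ factors as $\alpha_S(x)\beta_S(y)$, a product of bits depending on $x$ and a product of bits depending on $y$. Define vectors indexed by the triples $(\xi',\eta',S)$:
\[
\Phi(x)_{\xi',\eta',S}=\mathbf 1[\xi=\xi']\;c_{\xi',\eta',S}\;\alpha_S(x),\qquad
\Psi(y)_{\xi',\eta',S}=\mathbf 1[\eta=\eta']\;\beta_S(y).
\]
By Steps 1 and 3, for each fixed pair $(x,y)$,
\begin{equation}\label{eq:rank}
\Pr\big[\Phi(x)\cdot\Psi(y)=\mathbf 1[x\cdot y\in J]\big]\ge1-2s^{-3}.
\end{equation}
The length of these vectors and the time to compute all the coefficients are both at most
\[
2^{O(R\log\ell)}=2^{O(\lambda\sqrt\ell\log^{5/2}\ell)}.
\]
We choose $C\ge10$ large enough that this is at most $n^{0.1}$.

\paragraph*{Step 5: Evaluation.}
Sum the vectors $\Phi(x)$ over each group of $A$, and the vectors $\Psi(y)$ over each group of $B$. This takes $n^{1.1+o(1)}$ time. Since $\gamma\le0.1$, we have $n^{0.1}\le(n/s)^{0.17}$. So Theorem~\ref{theo:MM} computes all inner products between the group sums in $(n/s)^{2+o(1)}=n^{2-2\gamma+o(1)}$ time.

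Fix a pair of groups. By \eqref{eq:rank}, with probability at least $1-2/s$ their inner product equals the desired count modulo $q$. The count is at most $s^2<q$, so we obtain it exactly. Repeat the whole algorithm $O(\log n)$ times, take the majority value for each pair of groups, and add these values.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:algo}}

Part 1 is Theorem~\ref{theo:count} with $\ell=d$ and $J=\{0\}$.

For part 2, by Lemma~\ref{lm:standard}(3) it suffices to treat \IntMaxIP\ for $0<k\le3$. Let
\[
\gamma=\frac1{C'(\sqrt d+kd)\log^5d},
\]
where $C'\ge2$ is an absolute constant to be chosen. As in the proof of Theorem~\ref{theo:converse}, it is enough to decide $O(\log n)$ times whether some pair has positive inner product. The vectors in these tests lie in $I_N^{d+1}$, where $N\le2k\log n+O(\log d)$.

Apply Lemma~\ref{lm:leading} with $w=\lceil\gamma\log n\rceil$. Each test becomes $2N+1$ questions of the form: does some pair satisfy $X\cdot Y^{[s]}\in J_s$? The dimension of $X$ is at most the constant
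\[
\ell=(d+1)\big(\lceil2k/\gamma\rceil+1\big)=O(d+kd/\gamma),
\]
and $|J_s|\le5\ell2^w\le n^{2\gamma}$. With absolute hidden constants, we have
\[
\gamma^2\ell=O(\gamma^2d+\gamma kd)=O\Big(\frac1{C'\log^5d}\Big)\qquad\text{and}\qquad\log\ell=O(\log C'\cdot\log d).
\]
Hence $\gamma^2\ell\log^5\ell=O((\log C')^5/C')$, which is at most $1/C^2$ when $C'$ is large enough. Theorem~\ref{theo:count} then answers each question in $n^{2-2\gamma+o(1)}$ time, and the total time is $O(n^{2-\gamma})$.\qed

\begin{rem}\label{rem:barrier}
Theorem~\ref{theo:forward} indicates how far part 1 can be improved without progress on Boolean problems. Suppose $\alpha<1$ and $\IntOV_{n,d}$ can be solved in $O(n^{2-d^{-\alpha}})$ time for all large $d$. Choose $\eps=1/\WT O(c^{\alpha/(1-\alpha)})$ so that $2\eps\le(\ell+1)^{-\alpha}$. Then $\MaxIP_{n,c\log n}$ can be solved in $O(n^{2-\eps})$ time. For any $\alpha<1/3$, this would beat the $n^{2-1/\WT O(\sqrt c)}$ algorithm of Alman, Chan and Williams \cite{ACW16}.
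\end{rem}

\section{Future Works}

Our results stop short of the following statements.

\begin{itemize}
\item We have not proved or refuted OVC. By Theorem~\ref{theo:main}, doing so is the same as deciding whether Furthest Pair on $O(\log n)$-bit integer points has one subquadratic exponent in all constant dimensions.
\item Theorem~\ref{theo:converse} needs $O(\log n)$-bit entries. We do not know whether the equivalence holds for \IntMaxIP\ with much longer entries, or with real entries.
\item Can \IntMaxIP\ be solved in $n^{2-\omega(1/d)}$ time when its entries have a full $\log n$ bits? The loss in our proof comes from the factor $\lceil N/w\rceil$ in the dimension in Lemma~\ref{lm:leading}.
\item For Hopcroft's problem, there is a gap between the saving $1/\WT O(\sqrt d)$ of Theorem~\ref{theo:algo} and the threshold $d^{-1/3}$ of Remark~\ref{rem:barrier}.
\end{itemize}

\begin{thebibliography}{AESW91}\small

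\bibitem[ACW16]{ACW16} J.~Alman, T.~M. Chan, and R.~Williams. Polynomial representations of threshold functions and algorithmic applications. In \emph{FOCS}, 2016.

\bibitem[AESW91]{AESW91} P.~K. Agarwal, H.~Edelsbrunner, O.~Schwarzkopf, and E.~Welzl. Euclidean minimum spanning trees and bichromatic closest pairs. \emph{Discrete Comput. Geom.}, 6, 1991.

\bibitem[ALW14]{ALW14} A.~Abboud, K.~Lewi, and R.~Williams. Losing weight by gaining edges. In \emph{ESA}, 2014.

\bibitem[Ant26]{Ant26} Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint, October 2026.

\bibitem[AW15]{AW15} J.~Alman and R.~Williams. Probabilistic polynomials and Hamming nearest neighbors. In \emph{FOCS}, 2015.

\bibitem[AW17]{AW17} J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. In \emph{STOC}, 2017.

\bibitem[AWY15]{AWY15} A.~Abboud, R.~Williams, and H.~Yu. More applications of the polynomial method to algorithm design. In \emph{SODA}, 2015.

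\bibitem[CC88]{CC88} D.~V. Chudnovsky and G.~V. Chudnovsky. Algebraic complexities and algebraic curves over finite fields. \emph{J. Complexity}, 4, 1988.

\bibitem[Che18]{Che18} L.~Chen. On the hardness of approximate and exact (bichromatic) maximum inner product. In \emph{CCC}, 2018. arXiv:1802.02325.

\bibitem[Cop82]{Cop82} D.~Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.}, 11, 1982.

\bibitem[CW19]{CW19} L.~Chen and R.~Williams. An equivalence class for orthogonal vectors. In \emph{SODA}, 2019. arXiv:1811.12017.

\bibitem[CZ24]{CZ24} T.~M. Chan and D.~W. Zheng. Hopcroft's problem, log-star shaving, 2D fractional cascading, and decision trees. \emph{ACM Trans. Algorithms}, 2024. arXiv:2111.03744.

\bibitem[Gas26]{Gas26} S.~Gaspers. A refutation of \#ETH via Ring CSPs, and its algorithmic consequences. arXiv:2612.34699, 2026.

\bibitem[GS64]{GS64} E.~S. Golod and I.~R. Shafarevich. On the class field tower. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 28, 1964.

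\bibitem[GS00]{GS00} G.~van der Geer and R.~Schoof. Effectivity of Arakelov divisors and the theta divisor of a number field. \emph{Selecta Math.}, 6, 2000.

\bibitem[Gur03]{Gur03} V.~Guruswami. Constructions of codes from number fields. \emph{IEEE Trans. Inform. Theory}, 49, 2003.

\bibitem[Len86]{Len86} H.~W. Lenstra, Jr. Codes from algebraic number fields. In \emph{Mathematics and Computer Science II}, North-Holland, 1986.

\bibitem[Mat92]{Mat92} J.~Matou\v{s}ek. Efficient partition trees. \emph{Discrete Comput. Geom.}, 8, 1992.

\bibitem[Neu99]{Neu99} J.~Neukirch. \emph{Algebraic Number Theory}. Springer, 1999.

\bibitem[Ope26]{Ope26} OpenAI. The exponential time hypothesis is false. Preprint, October 2026.

\bibitem[Roq67]{Roq67} P.~Roquette. On class field towers. In J.~W.~S. Cassels and A.~Fr\"ohlich, editors, \emph{Algebraic Number Theory}, Chapter IX. Academic Press, 1967.

\bibitem[Rub18]{Rub18} A.~Rubinstein. Hardness of approximate nearest neighbor search. In \emph{STOC}, 2018.

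\bibitem[SXY26]{SXY26} B.~Saha, Y.~Xu, and C.~Ye. Furthest pair requires quadratic time in superconstant dimension under SETH. arXiv:2606.25887, 2026.

\bibitem[Wil05]{Wil05} R.~Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theoret. Comput. Sci.}, 348, 2005.

\bibitem[Wil18]{Wil18} R.~Williams. On the difference between closest, furthest, and orthogonal pairs: nearly-linear vs barely-subquadratic complexity. In \emph{SODA}, 2018.

\bibitem[Yao82]{Yao82} A.~C. Yao. On constructing minimum spanning trees in $k$-dimensional spaces and related problems. \emph{SIAM J. Comput.}, 11, 1982.

\end{thebibliography}

\end{document}
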